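\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Fav}{Fav}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title[A quantitative Besicovitch--Federer theorem]{A quantitative Besicovitch--Federer theorem\\ for orthogonal and generalized projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a quantitative Besicovitch--Federer projection theorem in every dimension and codimension, for arbitrary transversal families of projections. Suppose that a compact set carries a lower $n$-regular measure, and that the average measure of its projections to $\R^n$ is at least $\kappa$ times the total mass. Then one of the projections is bi-Lipschitz, with constant $O(1/\kappa)$, on a subset whose measure has an explicit lower bound.

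It follows that an Ahlfors $n$-regular set in $\R^d$ has big pieces of Lipschitz graphs if and only if its Favard length is uniformly large. This answers a question of David and Semmes in all dimensions; the planar case is due to D\k{a}browski. We also compare generalized and classical Favard lengths without assuming self-similarity, and we obtain a structure theorem for large unions of spheres with Lipschitz radii.
\end{abstract}
\maketitle

\section{Introduction}

This paper asks how much rectifiable structure a set must contain if its projections, linear or not, are large on average. We first recall what is known in the linear case.

\subsection{Orthogonal projections \& quantitative rectifiability}
For integers $1\le n<d$, the Favard length of a compact set $E\subset\R^d$ is
\[
\Fav(E)=\int_{G(d,n)}\cH^n(\pi_V(E))\,dV,
\]
where $\pi_V$ is the orthogonal projection onto the $n$-plane $V$. By the theorem of Besicovitch \cite{Bes39} and Federer \cite{Fed47}, if $\cH^n(E)<\infty$ and $\Fav(E)>0$, then $E$ meets some Lipschitz graph in positive measure. The theorem bounds neither the slope of the graph nor the size of the intersection.

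David and Semmes \cite[p.~29]{DS93a} asked whether an Ahlfors regular set whose Favard length is large in every ball must be uniformly rectifiable. They proved this under an additional flatness hypothesis \cite{DS93b}. Tao \cite{Tao09} gave a multiscale version of Besicovitch's argument. Martikainen and Orponen \cite{MO18} found big pieces of Lipschitz graphs from $L^2$ bounds on the projections in a ball of directions. Orponen \cite{Orp21} found them when, at every location and scale, all projections in a ball of directions are large.

A lower bound on Favard length only provides a measurable set of good directions, which may change from point to point. D\k{a}browski \cite{Dab24}, building on \cite{Dab22}, overcame this difficulty for Ahlfors regular sets in the plane. He remarked that an extension to $\R^d$ seems plausible. To our knowledge, none has appeared.

\subsection{Nonlinear projections \& transversality}
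Peres and Schlag \cite{PS00} identified transversality as the property behind many projection theorems. Hovila, J\"arvenp\"a\"a, J\"arvenp\"a\"a and Ledrappier \cite{HJJL12} proved the qualitative Besicovitch--Federer theorem for transversal families. On the quantitative side there are estimates for the four-corner set \cite{CDT22}, lower bounds \cite{BT23}, and nonlinear versions of Tao's theorems \cite{DT22,LT26}.

Our starting point is the work of {\L}aba, McDonald and Taylor \cite{LMT26}. They compare nonlinear and orthogonal projections in the plane between the scales $\delta$ and $\delta^2$. This transfers Favard length bounds to nonlinear families for self-similar sets and for certain random sets. A general set, however, may reveal its unrectifiability only along a very sparse sequence of scales, and then no single range $[\delta^2,\delta]$ detects it.

\subsection{The main result \& key difficulties}
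We prove a quantitative projection theorem directly for all transversal families, in all dimensions, and without linearizing. The task is to bound the number of scales at which $E$ enters a cone of fixed aperture around the fiber through a typical point. This is easy for very narrow cones, so the problem is to widen them.

The overall strategy comes from D\k{a}browski \cite{Dab22,Dab24}: one repeatedly enlarges a set of good directions, and pays for wider cones with gaps in the projection. We carry it out with three tools that work in any dimension.
\begin{enumerate}
\item A telescoping count of clusters in thin tubes compares wide and narrow cones for a single projection (Lemma \ref{widen}). Its topological input is only that a cube is connected.
\item A quantitative form of Besicovitch's density argument passes from one parameter to many nearby parameters (Lemma \ref{persist}).
\item Pigeonholing with a slowly varying count of scales gives a ball on which nearly all points share the same good parameters (Section \ref{sec-proof}). This takes the place of the tree of anisotropic rectangles in \cite{Dab24}.
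\end{enumerate}

\subsection{Applications}
For orthogonal projections we answer the question of David and Semmes for all $n$ and $d$ (Theorem \ref{thm-orth}). This contains the main theorem of \cite{Orp21}, and in the plane it improves the bounds of \cite{Dab24}. We then bound generalized Favard length in terms of classical Favard length for every lower regular set (Theorem \ref{thm-compare}). Finally, we show that a large union of spheres forces rectifiable structure in the set of centers (Theorem \ref{thm-spheres}).

\subsection{Notation and preliminaries}
We write $B(x,r)$ for closed balls in $\R^d$, and $D(\la,\rho)$ for open balls in the parameter space $\R^m$. Lebesgue measure is denoted by $|\cdot|$, and $\|\mu\|$ is the total mass of $\mu$. The constants $c,C$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on the dimensions and on the data in Definition \ref{def-trans}, unless stated otherwise. For $0<\kappa\le 1/2$ we put
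\[
\e(\kappa)=\exp\Big(-\exp\big(C\kappa^{-1}\log^2(1/\kappa)\big)\Big),
\]
where $C$ may change between occurrences.

\section{Main Results}

\begin{dfn}[Transversal families]\label{def-trans}
Let $X\subset\R^d$ be compact, let $m\ge n$, and let $\Phi:D(0,2)\times X\to\R^n$ be continuous. Write $\Phi_\la=\Phi(\la,\cdot)$, and for distinct $x,y\in X$ put
\[
\Psi_{x,y}(\la)=\frac{\Phi_\la(x)-\Phi_\la(y)}{|x-y|}.
\]
The family is \textbf{transversal} if there is $L\ge1$ with the following properties.
\begin{enumerate}
\item[(T1)] Each $\Psi_{x,y}$ is $C^1$, with $|\Psi_{x,y}|\le L$ and $\|\Psi_{x,y}'\|\le L$. The derivatives $\Psi'_{x,y}$ have a common modulus of continuity.
\item[(T2)] If $|\Psi_{x,y}(\la)|\le 1/L$, then all $n$ singular values of $\Psi'_{x,y}(\la)$ are at least $1/L$.
\end{enumerate}
The \textbf{generalized Favard length} of a compact set $E\subset X$ is $\Fav_\Phi(E)=\int_{D(0,1)}|\Phi_\la(E)|\,d\la$.
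\end{dfn}

By (T1), each $\Phi_\la$ is $L$-Lipschitz. No further smoothness in $x$ is assumed.

\begin{dfn}[Lower regular measures]
A finite Borel measure $\mu$ on $\R^d$ is \textbf{lower $n$-regular} on a compact set $E$ of positive diameter if
\begin{equation}\label{lower}
\mu(B(x,r))\ge r^n\qquad\text{for all }x\in E,\ 0<r\le\diam E.
\end{equation}
\end{dfn}

\subsection{The quantitative projection theorem}

\begin{thm}[Large Favard length gives a bi-Lipschitz piece]\label{thm-main}
Let $\Phi$ be transversal on $X$, let $E\subset X$ be compact, and let $\mu$ be lower $n$-regular on $E$. Suppose that $\Fav_\Phi(E)\ge\kappa\|\mu\|$, where $0<\kappa\le1/2$. Then there are $\la\in D(0,1)$ and a compact set $F\subset E$ such that
\[
\cH^n(F)\ge\e(\kappa)\|\mu\|\qquad\text{and}\qquad |\Phi_\la(x)-\Phi_\la(y)|\ge c\kappa|x-y|\quad\text{for all }x,y\in F.
\]
\end{thm}

We deduce this from a bound on the number of scales at which a cone is occupied. For $x\ne y$, let $j(x,y)$ be the integer $j\ge0$ with $2^{-j-1}<|x-y|/\diam E\le2^{-j}$. Define
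\[
\cB_j(\la,\rho)=\{x\in E:\ \text{some }y\in E\setminus\{x\}\text{ has }j(x,y)=j\text{ and }|\Psi_{x,y}(\la)|\le\rho\},
\]
and let $\nu(x,\la,\rho)=\#\{j:x\in\cB_j(\la,\rho)\}$.

\begin{thm}[Few occupied cones]\label{thm-count}
Let $\Phi$ be transversal on $X$, let $E\subset X$ be compact, and let $\mu$ be lower $n$-regular on $E$. For all $M\ge C$,
\[
\int_{D(0,1)}\Big|\Phi_\la\Big(\big\{x\in E:\ \nu(x,\la,c/M)>\exp(CM\log^2M)\big\}\Big)\Big|\,d\la\lesssim\frac{\|\mu\|}{M}.
\]
\end{thm}

\subsection{Orthogonal projections}
A closed set $E$ is Ahlfors $n$-regular if $\cH^n(E\cap B(x,r))$ is comparable to $r^n$ for all $x\in E$ and $0<r<\diam E$. It has \emph{big pieces of Lipschitz graphs} if, for all such $x$ and $r$, some $n$-dimensional graph with uniformly bounded Lipschitz constant contains a fixed proportion of $E\cap B(x,r)$.

\begin{thm}[The David--Semmes question]\label{thm-orth}
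Let $1\le n<d$.
\begin{enumerate}
\item[(a)] Let $\mu$ be lower $n$-regular on a compact set $E\subset\R^d$, and let $\Fav(E)\ge\kappa\|\mu\|$ with $0<\kappa\le1/2$. Then there is an $n$-dimensional Lipschitz graph $\Sigma$, with Lipschitz constant at most $C/\kappa$, such that $\cH^n(E\cap\Sigma)\ge\e(\kappa)\|\mu\|$. The constants depend only on $d$.
\item[(b)] An Ahlfors $n$-regular set $E\subset\R^d$ has big pieces of Lipschitz graphs if and only if there is $\kappa>0$ such that $\Fav(E\cap B(x,r))\ge\kappa r^n$ for all $x\in E$ and $0<r<\diam E$.
\end{enumerate}
\end{thm}

\begin{rmk}
For Ahlfors regular sets in the plane, \cite{Dab24} gives Lipschitz constant $\exp\exp(C_\epsilon\kappa^{-3-\epsilon})$ and relative measure $\exp(-\exp\exp(C_\epsilon\kappa^{-3-\epsilon}))$. Part (a) improves both bounds and needs no upper regularity. Lower regularity cannot be replaced by a bound on $\cH^n(E)$ alone, by the grid example of \cite[Proposition 6.1]{CDOV24}. We do not expect $\e(\kappa)$ to be optimal, and our estimates do not improve the known decay rates for planar self-similar sets.
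\end{rmk}

\subsection{Comparison of Favard lengths}

\begin{thm}[Comparison without self-similarity]\label{thm-compare}
Let $O\subset\R^m$ and $U\subset\R^d$ be open, and let $\Phi:O\times U\to\R^n$ be $C^2$. Assume that
\begin{equation}\label{infinitesimal}
|v|=1\ \text{ and }\ \partial_x\Phi(\la,x)v=0\quad\Longrightarrow\quad \partial_\la\big(\partial_x\Phi(\la,x)v\big)\text{ has rank }n.
\end{equation}
Fix compact sets $I\subset O$ and $X\subset U$. Let $\mu$ be lower $n$-regular on a compact set $E\subset X$, and suppose that $\int_I|\Phi_\la(E)|\,d\la\ge\kappa\|\mu\|$ with $0<\kappa\le1/2$. Then the conclusion of Theorem \ref{thm-orth}(a) holds, and
\[
\Fav(E)\ge\e(\kappa)\|\mu\|.
\]
The constants depend only on $\Phi$, $I$ and $X$.
\end{thm}

When $d=2$ and $m=n=1$, condition \eqref{infinitesimal} follows from the determinant condition in \cite{LMT26}.

\subsection{Unions of circles and spheres}

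\begin{thm}[Large unions of spheres]\label{thm-spheres}
Let $d\ge2$, $0<a<b$ and $0\le\theta<1$. Let $\mu$ be lower $1$-regular on a compact set $E\subset B(0,1)$, and let $r:E\to[a,b]$ be $\theta$-Lipschitz. Suppose that
\[
\Big|\bigcup_{x\in E}\partial B(x,r(x))\Big|\ge\kappa\|\mu\|,\qquad 0<\kappa\le1/2.
\]
Then some compact set $F\subset E$ with $\cH^1(F)\ge\e(\kappa)\|\mu\|$ embeds in $\R$ with bi-Lipschitz distortion at most $C/\kappa$. The constants depend only on $d,a,b,\theta$.
\end{thm}

In particular, the union is null if $E$ is purely unrectifiable. In \cite{LMT26} this is proved for planar self-similar sets and $C^2$ radius functions.

\subsection{Organization of the paper}
Section \ref{sec-geom} collects elementary facts about transversal families and tubes. Section \ref{sec-cones} proves the two lemmas on cones. Theorems \ref{thm-main} and \ref{thm-count} are proved in Section \ref{sec-proof}, and the applications in Section \ref{sec-app}.

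\section{Geometric properties of transversal families}\label{sec-geom}

Throughout Sections \ref{sec-geom}--\ref{sec-proof}, we let $\Phi,E,\mu$ be as in Theorem \ref{thm-count}, and we assume that $M$ exceeds a large constant.

Dilating the domain and the target by the same factor does not change the functions $\Psi$, so we assume that $\diam E=1$. We also assume that $\mu$ is supported on $E$. Indeed, if $p:\R^d\to E$ is a Borel nearest point map, then $p(B(x,r/2))\subset B(x,r)$ for $x\in E$, so $2^np_*\mu$ satisfies \eqref{lower}.

\begin{lem}[Stability of cones]\label{stable}
Let $x,y,x',y'\in E$ with $x\neq y$, and let $0<t\le1/8$. If $|x-x'|,|y-y'|\le t|x-y|$ and $|\la-\la'|\le t$, then
\[
|j(x',y')-j(x,y)|\le1,\qquad |\Psi_{x',y'}(\la')|\le2|\Psi_{x,y}(\la)|+4Lt.
\]
\end{lem}
\begin{proof}
We have $\frac34\le|x'-y'|/|x-y|\le\frac54$. By (T1), $|\Phi_{\la'}(x')-\Phi_{\la'}(y')|\le(|\Psi_{x,y}(\la)|+3Lt)|x-y|$.
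\end{proof}

We fix the constants
\[
c_1=\frac1{16L},\qquad c_2=\frac{c_1}{12L},\qquad A=\frac2{c_2}\ge12L.
\]

\begin{lem}[Sublevel sets]\label{sublevel}
There is a constant $\rho_0\in(0,1/8]$ with the following property. If $\Psi=\Psi_{x,y}$, $\la\in D(0,3/2)$ and $0<t\le\rho\le\rho_0$, then
\[
\big|\{\la'\in D(\la,\rho):|\Psi(\la')|\le t\}\big|\lesssim t^n\rho^{m-n}.
\]
If $|\Psi(\la)|\le c_1\rho$, then the reverse inequality also holds.
\end{lem}
\begin{proof}
We may assume that $|\Psi(\la)|\le(1+L)\rho\le1/L$, since otherwise the set is empty and $|\Psi(\la)|>c_1\rho$. Use orthonormal coordinates $(\alpha,\beta)\in\R^n\times\R^{m-n}$ centered at $\la$, with $\beta$ ranging over the kernel of $\Psi'(\la)$. By (T2), $T=\partial_\alpha\Psi(0,0)$ satisfies $\|T^{-1}\|\le L$.

Choose $\rho_0$ so that $\|\Psi'-\Psi'(\la)\|\le1/(2L)$ on $D(\la,\rho_0)$. There we have $|\Psi(\alpha,\beta)-\Psi(\tilde\alpha,\beta)|\ge|\alpha-\tilde\alpha|/(2L)$. Each slice of the sublevel set therefore has diameter at most $4Lt$, which gives the upper bound.

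Suppose that $|\Psi(\la)|\le c_1\rho$ and $|\beta|\le c_1\rho$. Then $|\Psi(0,\beta)|\le2c_1\rho$, so $\alpha\mapsto\alpha-T^{-1}\Psi(\alpha,\beta)$ is a $\frac12$-contraction of the ball $|\alpha|\le\rho/4$ into itself. Its fixed point is a zero of $\Psi(\cdot,\beta)$. Every $\alpha$ within $t/(4L)$ of this zero gives a point of the sublevel set. Integrating in $\beta$ gives the lower bound.
\end{proof}

Define the tubes
\[
T_\la(x,r)=\{y\in E:|\Phi_\la(y)-\Phi_\la(x)|<r\}.
\]
A pair $(x,\la)$ with $x\in E$ is \textbf{good} if $\mu(T_\la(x,r))\le Mr^n$ for all $r>0$. It is \textbf{good down to scale $\ell$} if $(x',\la)$ is good for some $x'\in E\cap B(x,\ell)$. Both conditions are closed, by Fatou's lemma and the compactness of $E$.

\begin{lem}[Most of a projection comes from good points]\label{good}
For every $\la$,
\[
\big|\Phi_\la(\{x\in E:(x,\la)\text{ is not good}\})\big|\lesssim\|\mu\|/M.
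\]
Also, $|\Phi_\la(S)|\lesssim\mu(S)$ for every Borel set $S\subset E$.
\end{lem}
\begin{proof}
The first claim is the Hardy--Littlewood weak type inequality for the measure $(\Phi_\la)_*\mu$. For the second, let $O\supset S$ be open. There are disjoint balls $B(x_i,r_i)\subset O$, with $x_i\in S$ and $r_i\le1$, whose fivefold dilates cover $S$. Thus $|\Phi_\la(S)|\lesssim\sum r_i^n\le\mu(O)$ by \eqref{lower}. Take the infimum over $O$.
\end{proof}

\begin{lem}[Good tubes contain few separated points]\label{tube}
Let $(x,\la)$ be good down to scale $\ell>0$. Let $r\ge\ell$ and $a\ge1$.
\begin{enumerate}
\item[(i)] $\mu(T_\la(x,ar))\lesssim Ma^nr^n$.
\item[(ii)] A subset of $T_\la(x,ar)$ with mutual distances at least $r$ has $O(Ma^n)$ points.
\item[(iii)] There are $O(Ma^n)$ integers $j$ with $2^{-j}\ge\ell$ such that $j=j(x,y)$ for some $y\in T_\la(x,a\ell)$.
\end{enumerate}
\end{lem}
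\begin{proof}
If $(x',\la)$ is good and $|x-x'|\le\ell$, then $T_\la(x,ar)\subset T_\la(x',(a+L)r)$. This gives (i).

In (ii) we may assume that $r\le1$. The balls of radius $r/3$ about the points are disjoint, and their intersections with $E$ lie in $T_\la(x,(a+L)r)$. Now use \eqref{lower} and (i).

For (iii), choose one point $y$ for each $j$. The points chosen for indices of the same parity have mutual distances at least $\ell$, so (ii) applies.
\end{proof}

\section{Comparison of wide and narrow cones}\label{sec-cones}

The first lemma concerns a single projection. If $E$ enters a wide cone, then nearby either $E$ enters a narrow cone, or the local projection of $E$ has a hole. Holes can in turn be charged to narrow cones.

\begin{lem}[Widening a cone]\label{widen}
There is a constant $c_3>0$ for which the following holds. Fix $\la$, an aperture $0<\rho\le c_3/M$, and an integer $k\ge0$. Let $F\subset E$ and $b:F\to\{k,k+1,\dots\}$ be Borel. Assume that $(x,\la)$ is good down to scale $2^{-b(x)}$ for every $x\in F$. Put
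\[
F_j=\{x\in F:b(x)\ge j\},\qquad F_j^*=\{x\in E:\dist(x,F_j)<2^{-j}\}.
\]
Then
\begin{equation}\label{eq-widen}
\sum_{j\ge k}\mu\big(F_j\cap\cB_j(\la,\rho)\big)\le M^C\Big(\mu(F_k^*)+\sum_{j\ge k}\mu\big(F_j^*\cap\cB_j(\la,\rho/A)\big)\Big).
\end{equation}
\end{lem}

\begin{proof}
Denote the quantity in parentheses on the right of \eqref{eq-widen} by $H$. Put
\[
r_j=4n\rho2^{-j}\le2^{-j-1},\qquad F_j'=\{x\in F:2^{-b(x)}\le r_j\}\subset F_j.
\]
The sets $F_j'$ decrease with $j$. By Lemma \ref{tube}(iii), each $x\in F$ lies in $(F_j\setminus F'_j)\cap\cB_j(\la,\rho)$ for only $O(M)$ indices $j$. So we may replace $F_j$ by $F_j'$ on the left of \eqref{eq-widen}.

Take a grid of half-open cubes of side $r_k$ in $\R^n$. Bisect repeatedly, so that the cubes of generation $j$ have side $r_j$. Call $x$ \emph{$j$-central} if $\Phi_\la(x)$ is at distance more than $\rho2^{-j}$ from the boundary of its cube of generation $j$. Under a uniformly random translation of the grid, this has probability $(1-\frac1{2n})^n\ge\frac12$. It therefore suffices to prove, for every position of the grid, that
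\begin{equation}\label{eq-central}
\sum_{j\ge k}\mu\{x\in F_j'\cap\cB_j(\la,\rho):x\text{ is $j$-central}\}\le M^CH.
\end{equation}

\emph{Step 1: Clusters.} Let $Q$ be a cube of generation $j$ that meets $\Phi_\la(F_j')$. Join two points of $F_j'\cap\Phi_\la^{-1}(Q)$ if their distance is at most $16n^2A2^{-j}$. The components of this graph are the \emph{clusters of generation $j$ over $Q$}. Each has \emph{weight} $r_j^n$.

By Lemma \ref{tube}, the set $E\cap\Phi_\la^{-1}(Q)$ has measure $O(Mr_j^n)$ and is covered by $O(M)$ balls of radius $r_j$. Hence there are $O(M)$ clusters over $Q$, each of diameter $O(M2^{-j})$. Every cluster of generation $j+1$ lies in exactly one cluster of generation $j$, of which it is a \emph{child}. A cluster has $O(M)$ children.

If one point is chosen from each cluster of generation $j$, then the balls of radius $r_j$ about these points have bounded overlap on $E$. Indeed, the balls containing a given point of $E$ come from $O(1)$ cubes, and from at most one cluster over each cube. Let $S_j$ be the total weight of generation $j$. Then \eqref{lower} gives
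\begin{equation}\label{eq-top}
S_k\lesssim\mu(F_k^*).
\end{equation}

\emph{Step 2: Steep clusters.} Call a cluster $\cC$ of generation $j$ \emph{steep} if there are $p\in\cC$ and $p'\in E$ with
\[
M^{-2}2^{-j}\le|p-p'|\le M^22^{-j},\qquad|\Psi_{p,p'}(\la)|\le\frac{\rho}{4A}.
\]
In this case, by Lemma \ref{stable}, every point of $E\cap B(p,M^{-3}r_j)$ lies in $F_j^*\cap\cB_{j'}(\la,\rho/A)$ for some $j'$ with $|j'-j|\le C\log M$. By \eqref{lower} and bounded overlap, the total weight $W_{\rm steep}$ of all steep clusters satisfies
\[
W_{\rm steep}\lesssim M^{3n}\sum_{j\ge k}\ \sum_{|j'-j|\le C\log M}\mu\big(F_j^*\cap\cB_{j'}(\la,\rho/A)\big).
\]
For $x\in F_k^*$, the indices $j\ge k$ with $x\in F_j^*$ form an interval. Only $O(\log M)$ of the relevant $j'$ lie outside that interval, and each $j'$ is counted $O(\log M)$ times. Therefore
\begin{equation}\label{eq-steep}
W_{\rm steep}\le M^CH.
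\end{equation}

\emph{Step 3: Holes.} A cluster over $Q$ \emph{has a hole} if one of the $2^n$ subcubes of $Q$ in the next generation has no child of that cluster over it. Let $W_{\rm hole}$ be the total weight of such clusters.

Suppose that a cluster of generation $j$ has two children over the same cube. Take a point in each. These points are more than $16n^2A2^{-j-1}$ apart, while their images are within $\sqrt n\,r_{j+1}$. So the cluster is steep.

It follows that the children of a cluster which is not steep have total weight at most $r_j^n$. If it has a hole, their total weight is at most $(1-2^{-n})r_j^n$. The children of a steep cluster have total weight $O(Mr_j^n)$. Hence
\[
S_{j+1}\le S_j-2^{-n}W_{{\rm hole},j}+CMW_{{\rm steep},j},
\]
where the index $j$ restricts the weights to generation $j$. Summing in $j$ and using \eqref{eq-top} and \eqref{eq-steep}, we get
\begin{equation}\label{eq-hole}
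W_{\rm hole}\lesssim S_k+MW_{\rm steep}\le M^CH.
\end{equation}

\emph{Step 4: The dichotomy.} Fix the integer $q$ with $M^2\le2^q<2M^2$. Let $x\in F_j'\cap\cB_j(\la,\rho)$ be $j$-central, and let $\cC$ be its cluster of generation $j$, lying over $Q$. We claim that either $\cC$ is steep, or there is a hole in $\cC$ or in one of its descendants of generation less than $j+q$.

Assume that there is no such hole. By induction, each subcube of $Q$ of generation $j+q$ meets $\Phi_\la(\cC)$. Choose $y\in E$ with $j(x,y)=j$ and $|\Psi_{x,y}(\la)|\le\rho$. Since $x$ is $j$-central, $\Phi_\la(y)\in Q$.

By Step 1, the distances from $x$ to the points of $\cC\cup\{y\}$ lie in $O(M)$ intervals of length $2r_j$. If $c_3$ is small, these have total length at most $2^{-j-2}$. As $|x-y|>2^{-j-1}$, some subinterval of $(0,|x-y|)$ of length $\gtrsim2^{-j}/M$ contains none of the distances. We obtain a partition
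\[
\cC\cup\{y\}=P\cup P',\qquad x\in P,\quad y\in P',\quad\dist(P,P')\gtrsim2^{-j}/M.
\]

Each subcube of $Q$ of generation $j+q$ meets $\Phi_\la(P)$ or $\Phi_\la(P')$, and both cases occur. Since $Q$ is connected, a subcube of the first kind equals or touches a subcube of the second kind. So there are $p\in P\subset\cC$ and $p'\in P'$ with $|\Phi_\la(p)-\Phi_\la(p')|\lesssim2^{-q}r_j$. They satisfy
\[
2^{-j}/M\lesssim|p-p'|\lesssim M2^{-j},\qquad|\Psi_{p,p'}(\la)|\lesssim\rho/M.
\]
Since $M$ is large, $\cC$ is steep. This proves the claim.

The measure of a cluster is at most $CM$ times its weight. By the claim, the left side of \eqref{eq-central} is therefore $\lesssim M(W_{\rm steep}+2^{qn}W_{\rm hole})$. Now \eqref{eq-steep} and \eqref{eq-hole} finish the proof.
\end{proof}

The second lemma concerns a single point $x$. It shows that an occupied cone forces many nearby cones to be occupied, with apertures given by their distance to the good parameters.

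\begin{lem}[Occupied cones persist]\label{persist}
Let $x\in E$, $\ell>0$ and $\Gamma\subset D(0,5/4)$. Assume that $(x,g)$ is good down to scale $\ell$ for every $g\in\Gamma$. Suppose that
\[
\la\in\Gamma,\qquad 2^j\ell\le\rho\le\rho_0,\qquad x\in\cB_j(\la,c_2\rho).
\]
Then there is an open set $W\subset D(\la,\rho)$, with $|W|\gtrsim\rho^m/M$, such that for each $\xi\in W$ some $y'\in E$ satisfies
\[
|j(x,y')-j|\le1,\qquad|\Psi_{x,y'}(\xi)|\le\dist(\xi,\Gamma)+2^j\ell.
\]
\end{lem}

\begin{proof}
Choose $y$ with $j(x,y)=j$ and $|\Psi_{x,y}(\la)|\le c_2\rho$. Let $Y=E\cap B(y,c_2\rho|x-y|)$. By Lemma \ref{stable}, every $y'\in Y$ has $|j(x,y')-j|\le1$ and $|\Psi_{x,y'}(\la)|\le c_1\rho/2$. Put
\[
t=2^{j-1}\ell,\qquad f(\zeta)=\mu\{y'\in Y:|\Psi_{x,y'}(\zeta)|\le t\},\qquad Z=\{\zeta\in D(\la,\rho/2):f(\zeta)>0\}.
\]
By Fubini's theorem, the lower bound in Lemma \ref{sublevel}, and \eqref{lower},
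\begin{equation}\label{eq-flower}
\int_Zf\gtrsim\mu(Y)\,t^n\rho^{m-n}\gtrsim2^{-jn}t^n\rho^m.
\end{equation}

For $\zeta\in Z$ let $r=r(\zeta)=\dist(\zeta,\Gamma)+t$, so that $t\le r\le\rho$. Pick $g\in\Gamma\cap D(\zeta,r)$. If $y'\in Y$ and $|\Psi_{x,y'}|\le t$ somewhere in $D(\zeta,r)$, then $|\Psi_{x,y'}(g)|\le3Lr$, and so $y'\in T_g(x,7Lr2^{-j})$. Since $r2^{-j}\ge\ell/2$, Lemma \ref{tube}(i) shows that these points $y'$ have measure $O(Mr^n2^{-jn})$. The upper bound in Lemma \ref{sublevel} now gives
\begin{equation}\label{eq-fupper}
\int_{D(\zeta,r(\zeta))}f\lesssim M2^{-jn}t^n\,r(\zeta)^m.
\end{equation}

By the Vitali covering lemma, there are points $\zeta_i\in Z$, with $r_i=r(\zeta_i)$, such that the balls $D_i=D(\zeta_i,r_i/(10L))$ are disjoint and the balls $D(\zeta_i,r_i)$ cover $Z$. From \eqref{eq-flower} and \eqref{eq-fupper} we get $\sum r_i^m\gtrsim\rho^m/M$. Let $W=\bigcup D_i\subset D(\la,\rho)$.

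If $\xi\in D_i$, then $r_i\le\dist(\xi,\Gamma)+t+r_i/10$. Since $f(\zeta_i)>0$, some $y'\in Y$ satisfies
\[
|\Psi_{x,y'}(\xi)|\le t+r_i/10\le\dist(\xi,\Gamma)+2t.\qedhere
\]
\end{proof}

\section{Proof of the projection theorems}\label{sec-proof}

Set
\[
\sigma=\frac{c_3}{AM},\qquad N=\big\lceil\exp(C_0M\log^2M)\big\rceil.
\]
The large constant $C_0$ is chosen at the end of the next proof. No other constant in that proof depends on it.

\begin{prop}\label{prop-cap}
Let $\la_0\in D(0,1)$ and $J=D(\la_0,\sigma)$. Let $\Omega$ be the set of good pairs $(x,\la)\in E\times J$ with $\nu(x,\la,\sigma)>N^3$, and write $\Omega_x=\{\la:(x,\la)\in\Omega\}$. Then
\[
\int|\Omega_x|\,d\mu(x)\le\sigma^m\|\mu\|/M.
\]
\end{prop}

\begin{proof}
Suppose not. Then the set $E_0=\{x:|\Omega_x|\ge\sigma^m/(2M)\}$ satisfies $\mu(E_0)\gtrsim\|\mu\|/M$.

\emph{Step 1: A slowly varying count of scales.} For $x\in E$ define
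\[
w_j(x)=\max\Big\{0,\ 1-\frac{2^j}{\sigma}\dist\big(x,\cB_j(\la_0,2L\sigma)\big)\Big\},\qquad s_j(x)=\sum_{h=0}^jw_h(x),
\]
where $w_j=0$ if the set is empty. For every $\la\in J$, (T1) and Lemma \ref{stable} with $t=2\sigma$ give
\begin{align}
x\in\cB_j(\la,\sigma)&\ \Longrightarrow\ w_j(x)=1,\label{eq-w1}\\
w_j(x)>0&\ \Longrightarrow\ x\in\cB_{j'}(\la,A\sigma)\text{ for some }j'\text{ with }|j'-j|\le1.\label{eq-w2}
\end{align}
Moreover, if $|x-x'|\le2^{-j}$, then
\begin{equation}\label{eq-slow}
|s_j(x)-s_j(x')|\le\sum_{h\le j}\min\{1,2^{h-j}/\sigma\}\lesssim\log M.
\end{equation}

\emph{Step 2: A ball with a common set of good parameters.} For $i\ge1$, let $b_i(x)$ be the least $j$ with $s_j(x)\ge iN$, or $\infty$ if there is none. Put
\[
\Gamma_i(x)=\{\la\in J:(x,\la)\text{ is good down to scale }2^{-b_i(x)}\}
\]
if $b_i(x)<\infty$, and $\Gamma_i(x)=\emptyset$ otherwise. These sets decrease with $i$. Hence we can fix $1\le i<N^2$ such that
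\[
\int|\Gamma_i(x)\setminus\Gamma_{i+3}(x)|\,d\mu(x)\lesssim\sigma^m\|\mu\|/N^2.
\]
The centered maximal operator of $\mu$ is of weak type $(1,1)$, with a constant depending only on $d$ \cite[Theorem 2.19]{Mat95}. So there is $x_0\in E_0$ such that
\begin{equation}\label{eq-max}
\int_{B(x_0,r)}|\Gamma_i(x)\setminus\Gamma_{i+3}(x)|\,d\mu(x)\lesssim\frac{M\sigma^m}{N^2}\,\mu(B(x_0,r))\qquad\text{for all }r>0.
\end{equation}

Since $\Omega_{x_0}\ne\emptyset$, \eqref{eq-w1} shows that $j_0=b_{i+1}(x_0)$ is finite. Since $x_0$ belongs to a good pair,
\[
\mu(B(x_0,2^{-j_0}))\lesssim M2^{-j_0n}\lesssim M\mu(B(x_0,2^{-j_0-1})).
\]
Choose $k>j_0$ so that $2^{k-j_0}$ is a sufficiently large constant multiple of $MN$. By pigeonholing among annuli of width $2^{-k}$, we find $r\in[2^{-j_0-1},2^{-j_0}]$ such that
\[
R=E\cap B(x_0,r)\quad\text{and}\quad R'=E\cap B(x_0,r-2^{-k})\quad\text{satisfy}\quad\mu(R\setminus R')\le\frac{\mu(R)}{2N}.
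\]

Let $x\in R$. By \eqref{eq-slow}, $s_j(x)=(i+1)N+O(\log N)$ for $j_0\le j\le k$. This has two consequences. First, $b_i(x)\le j_0$, so $|x-x_0|\le2^{-b_i(x)}$ and hence $\Omega_{x_0}\subset\Gamma_i(x)$. Second, $b(x):=b_{i+3}(x)>k$, and
\begin{equation}\label{eq-block}
\sum_{k\le j\le b(x)}w_j(x)\le3N,\qquad\text{while}\qquad\sum_{k\le j\le b(x)}w_j(x)\ge N\ \text{ if }b(x)<\infty.
\end{equation}

Define
\[
R_\la=\{x\in R':\la\in\Gamma_{i+3}(x)\},\qquad G=\{\la\in\Omega_{x_0}:\mu(R\setminus R_\la)\le\mu(R)/N\}.
\]
If $x\in R_\la$, then $b(x)<\infty$ and $(x,\la)$ is good down to scale $\ell(x):=2^{-b(x)}$. If $\la\in\Omega_{x_0}\setminus G$, then $\la\in\Gamma_i(x)\setminus\Gamma_{i+3}(x)$ for a set of $x\in R$ of measure at least $\mu(R)/(2N)$. So \eqref{eq-max} gives $|\Omega_{x_0}\setminus G|\lesssim M\sigma^m/N$, and therefore
\begin{equation}\label{eq-G}
|G|\ge\sigma^m/(4M).
\end{equation}

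\emph{Step 3: A doubling inequality.} For $\la\in G$ and $x\in R$, let
\[
u(x,\la,\rho)=\#\{k\le j\le b(x):x\in\cB_j(\la,\rho)\},\qquad v(\la,\rho)=1+\frac1{\mu(R)}\int_{R_\la}u(x,\la,\rho)\,d\mu(x).
\]
By \eqref{eq-w1} and \eqref{eq-block}, $u(x,\la,\rho)\le3N$ whenever $\rho\le\sigma$. By \eqref{eq-w2} and \eqref{eq-block}, $u(x,\la,A\sigma)\ge N/3-2$ on $R_\la$. Hence
\begin{equation}\label{eq-large}
v(\la,A\sigma)\ge N/6\qquad\text{for all }\la\in G.
\end{equation}

We claim that, with $K=M^C\ge M^3$,
\begin{equation}\label{eq-doubling}
v(\la,A\rho)\le Kv(\la,\rho)\qquad\text{for all }\la\in G,\ 0<\rho\le\sigma.
\end{equation}
Apply Lemma \ref{widen} with $F=R_\la$ and aperture $A\rho$. Since $R_\la\subset R'$, we have $F_k^*\subset R$. If $x\in F_j^*$, then $s_j(x)\le(i+3)N+O(\log M)$ by \eqref{eq-slow}. By \eqref{eq-w1}, each $x$ therefore lies in $F_j^*\cap\cB_j(\la,\rho)$ for only $O(\log M)$ indices $j>b(x)$. Thus
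\[
\sum_{j\ge k}\mu\big(F_j^*\cap\cB_j(\la,\rho)\big)\le\int_R\big(u(x,\la,\rho)+C\log M\big)\,d\mu\le\big(v(\la,\rho)+3+C\log M\big)\mu(R).
\]
The last step uses $u\le3N$ on $R\setminus R_\la$. This proves \eqref{eq-doubling}.

\emph{Step 4: Passing to a ball of high density.} Let $g\in G$. By Lemma \ref{tube}(iii), $u(x,g,\rho)\lesssim M$ when $x\in R_g$ and $\rho<\ell(x)$. By dominated convergence, $v(g,\rho)\le K$ for all small $\rho$. So for $P\ge K$ we may define $\rho_P(g)$ as the largest $\rho\in\{\sigma,\sigma/2,\sigma/4,\dots\}$ with $v(g,\rho)\le P$. The open sets
\[
U_P=\bigcup_{g\in G}D(g,\rho_P(g))
\]
increase with $P$, and $G\subset U_P\subset D(\la_0,2\sigma)$.

Choose $\eta=c/M$ so that the set in Lemma \ref{persist} has $|W|\ge2\eta\rho^m$. We claim that, for $\la\in G$ and $0<\rho\le\sigma$,
\begin{equation}\label{eq-density}
|D(\la,\rho)\setminus U_P|\le\eta\rho^m\quad\Longrightarrow\quad v(\la,c_2\rho)\le K^2P.
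\end{equation}

Assume the left side. Choose a countably valued Borel map $g:U_P\to G$ such that $|\xi-g(\xi)|<\rho_P(g(\xi))$. Fix $x\in R_\la$, and write $\ell=\ell(x)$. Of the indices counted by $u(x,\la,c_2\rho)$, only $O(M)$ have $2^j\ell>\rho$, by Lemma \ref{tube}(iii). For each of the others, apply Lemma \ref{persist} with $\Gamma=\{g\in G:x\in R_g\}$. This gives a set $W_j$ with $|W_j\cap U_P|\ge\eta\rho^m$.

We bound the number of sets $W_j$ that contain a given $\xi\in U_P$. Write $g=g(\xi)$. If $x\notin R_g$, we use the bound $3N$. Suppose that $x\in R_g$ and $\xi\in W_j$. Then $\dist(\xi,\Gamma)\le\rho_P(g)$, so some $y'$ with $|j(x,y')-j|\le1$ satisfies
\[
|\Psi_{x,y'}(g)|\le2L\rho_P(g)+2^j\ell.
\]
According to which term is larger, either $|\Psi_{x,y'}(g)|\le A\rho_P(g)$ or $y'\in T_g(x,5\ell)$. The second case occurs for $O(M)$ indices $j$, by Lemma \ref{tube}(iii). So the number of sets $W_j$ containing $\xi$ is at most
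\[
\varphi_g(x)=3N\,\mathbf 1_{R\setminus R_g}(x)+C\big(M+u(x,g,A\rho_P(g))\big)\mathbf 1_{R_g}(x).
\]
Consequently,
\[
u(x,\la,c_2\rho)\le CM+\frac1{\eta\rho^m}\int_{D(\la,\rho)\cap U_P}\varphi_{g(\xi)}(x)\,d\xi.
\]
By \eqref{eq-doubling} and the definition of $G$, we have $\int_R\varphi_g\,d\mu\lesssim(M+KP)\mu(R)$ for every $g\in G$. Integrating over $x\in R_\la$ gives $v(\la,c_2\rho)\le CM(M+KP)\le K^2P$. This proves \eqref{eq-density}.

\emph{Step 5: Iteration.} Let $P\ge K$ and $P'=K^3P$. Suppose that $\rho_{P'}(\la)<\sigma$ for every $\la\in G$. For $\rho=\rho_{P'}(\la)$ we then have $v(\la,2\rho)>P'$. As $Ac_2=2$, \eqref{eq-doubling} gives $v(\la,c_2\rho)>K^2P$. So by \eqref{eq-density},
\[
|D(\la,\rho_{P'}(\la))\setminus U_P|>\eta\,\rho_{P'}(\la)^m\qquad\text{for all }\la\in G.
\]
The union of these balls is $U_{P'}$. By the Vitali covering lemma, $|U_{P'}\setminus U_P|\gtrsim\eta|U_{P'}|$. Hence
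\[
|U_{P'}|\ge(1+c/M)|U_P|.
\]

By \eqref{eq-G}, all the measures $|U_P|$ lie between $\sigma^m/(4M)$ and $C\sigma^m$. Starting from $P=K$, this growth can therefore continue for only $O(M\log M)$ steps. So there are $P\le K^{CM\log M}$ and $\la\in G$ with $\rho_P(\la)=\sigma$. By \eqref{eq-doubling},
\[
v(\la,A\sigma)\le KP\le\exp(CM\log^2M).
\]
This contradicts \eqref{eq-large} if $C_0$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-count}]
Cover $D(0,1)$ by $O(\sigma^{-m})$ balls $J$ as in Proposition \ref{prop-cap}. Then
\[
\int_{D(0,1)}\mu\{x:(x,\la)\text{ is good and }\nu(x,\la,\sigma)>N^3\}\,d\la\lesssim\|\mu\|/M.
\]
Apply the second part of Lemma \ref{good} to these sets, and the first part to the points that are not good.
\end{proof}

For Ahlfors regular sets and orthogonal projections, the passage from few occupied cones to a Lipschit graph is due to Martikainen and Orponen \cite{MO18}. Here we use a random coloring.

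\begin{proof}[Proof of Theorem \ref{thm-main}]
Take $M=C/\kappa$, with $C$ so large that the integral in Theorem \ref{thm-count} is at most $\kappa\|\mu\|/2$. Then for some $\la\in D(0,1)$, the set
\[
S=\Phi_\la(E)\setminus\Phi_\la(\{x:\nu(x,\la,\sigma)>N^3\})
\]
has $|S|\gtrsim\kappa\|\mu\|$.

For each $j\ge0$, divide $\R^d$ into a grid of cubes of side $2^{-j-1}/\sqrt d$. Color these cubes by their integer coordinates modulo $4d$. Two points with $j(x,y)=j$ then have different $j$-th colors.

Choose colors $\omega_0,\omega_1,\dots$ independently and uniformly. Let $E_\omega$ consist of those $x\in E$ whose $j$-th color is $\omega_j$ for every $j$ with $x\in\cB_j(\la,\sigma)$. If distinct points $x,y\in E_\omega$ had $|\Psi_{x,y}(\la)|\le\sigma$, then both would lie in $\cB_j(\la,\sigma)$ for $j=j(x,y)$. They would then have the same $j$-th color, which is impossible. Hence $|\Phi_\la(x)-\Phi_\la(y)|\ge\sigma|x-y|$ on $E_\omega$, and also on its closure.

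Each point of $S$ lies in $\Phi_\la(E_\omega)$ with probability at least $(4d)^{-dN^3}$. The set $\{(\omega,z):z\in\Phi_\la(E_\omega)\}$ is analytic, so Fubini's theorem gives an $\omega$ with
\[
|\Phi_\la(E_\omega)|\gtrsim(4d)^{-dN^3}\kappa\|\mu\|.
\]
Take $F=\overline{E_\omega}$, and note that $\cH^n(F)\gtrsim|\Phi_\la(F)|$.
\end{proof}

\section{Lipschitz graphs and unions of spheres}\label{sec-app}

In each application we cut the parameter space, and sometimes $E$, into boundedly many pieces. By subadditivity, one piece keeps a fixed proportion of the Favard length. The measure $\mu$ remains lower regular on every compact subset of $E$ of positive diameter.

\begin{proof}[Proof of Theorem \ref{thm-orth}]
Write $x=(x',x'')\in\R^n\times\R^{d-n}$, and let $\Phi_\la(x)=x'+\la x''$, where $\la$ is an $n\times(d-n)$ matrix. With $v=(x-y)/|x-y|$, we have $\Psi_{x,y}(\la)=v'+\la v''$. All singular values of $\Psi'_{x,y}$ equal $|v''|$. If $|\la|\le2$ and $|\Psi_{x,y}(\la)|\le1/2$, then $|v''|\ge1/6$. So the family is transversal.

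The map $\Phi_\la$ is $\pi_V$, with $V=(\ker\Phi_\la)^\perp$, followed by a uniformly bi-Lipschitz linear map. Finitely many rotations of the chart $D(0,1)\ni\la\mapsto V$ cover $G(d,n)$, and $dV$ is comparable to $d\la$ in each.

Theorem \ref{thm-main} thus gives a plane $V$ and a set $F\subset E$ with $\cH^n(F)\ge\e(\kappa)\|\mu\|$, such that $|\pi_V(x-y)|\gtrsim\kappa|x-y|$ on $F$. So $F$ is the graph of an $O(1/\kappa)$-Lipschitz map $\pi_V(F)\to V^\perp$. Extending this map to $V$ proves (a).

For (b), a fixed multiple of $\cH^n|_{E\cap B(x,3r)}$ is lower $n$-regular on $E\cap B(x,r)$, and its mass is comparable to $r^n$. So the Favard length condition and (a) give big pieces of Lipschitz graphs. Conversely, on a Lipschitz graph over $V$, the projections $\pi_{V'}$ are uniformly bi-Lipschitz for all $V'$ in a ball about $V$. The radius of this ball depends only on the Lipschitz constant, which gives the Favard length condition.
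\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-compare}]
For $x,y$ in a ball contained in $U$, and $v=(x-y)/|x-y|$,
\[
\Psi_{x,y}(\la)=\int_0^1\partial_x\Phi(\la,y+t(x-y))\,v\,dt.
\]
This gives (T1) on small balls. It also shows that $\Psi_{x,y}$ is $C^1$-close to $\la\mapsto\partial_x\Phi(\la,x)v$ when $|x-y|$ is small. By \eqref{infinitesimal} and compactness, the norm of the latter function plus the smallest singular value of its derivative is bounded below near $I\times X$. This gives (T2).

So $I\times X$ is covered by finitely many products of balls on which the family is transversal, after the parameter is rescaled. Theorem \ref{thm-main} gives a parameter $\la$ and a set $F\subset E$ with $\cH^n(F)\ge\e(\kappa)\|\mu\|$, on which $|\Psi_{x,y}(\la)|\gtrsim\kappa$.

Divide $F$ into $O(\kappa^{-d})$ pieces of diameter at most $c\kappa$, and keep a piece $F'$ of largest measure. Let $T=\partial_x\Phi(\la,x_1)$ for some $x_1\in F'$. If $c$ is small, then $|T(x-y)|\gtrsim\kappa|x-y|$ on $F'$. Hence $|\pi_V(x-y)|\gtrsim\kappa|x-y|$ on $F'$, where $V$ is an $n$-plane containing $(\ker T)^\perp$. This gives the required graph.

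The same inequality holds for every $V'$ within distance $c\kappa$ of $V$. Therefore $\Fav(E)\gtrsim\kappa^{n(d-n)+n}\cH^n(F')$, and the powers of $\kappa$ are absorbed in $\e(\kappa)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-spheres}]
After subdividing and translating, we may assume that $E\subset B(0,\delta)$, where $\delta$ is small in terms of $d,a,b,\theta$. For $x\in E$ and $r\in[a,b]$, the sphere $\partial B(x,r)$ meets the ray in the direction $e\in S^{d-1}$ exactly once, at distance
\[
P(e,x,r)=x\cdot e+\big(r^2-|x|^2+(x\cdot e)^2\big)^{1/2}
\]
from the origin. Put $\Phi_e(x)=P(e,x,r(x))$. In polar coordinates, the volume of the union is $\lesssim\int_{S^{d-1}}|\Phi_e(E)|\,de$.

The function $P$ is smooth, and its gradient in $(x,r)$ at $x=0$ is $(e,1)$. Hence
\[
\Psi_{x,y}(e)=v\cdot e+\frac{r(x)-r(y)}{|x-y|}+O(\delta),\qquad v=\frac{x-y}{|x-y|},
\]
where the error is measured in $C^2(S^{d-1})$. This gives (T1).

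If $|\Psi_{x,y}(e)|\le(1-\theta)/4$ and $\delta$ is small, then $|v\cdot e|\le(1+\theta)/2<1$. The spherical gradient of $\Psi_{x,y}$ at $e$ is then bounded below, which gives (T2). The result follows from Theorem \ref{thm-main} with $n=1$, applied in one of finitely many charts of $S^{d-1}$.
\end{proof}

\end{document}
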